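\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Lin}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sbar}{\overline{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Stable solutions of the Alt--Phillips problem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

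\begin{abstract}
We show that for $0<\gamma\le 3/4$ every classical stable solution of the $\gamma$-Alt--Phillips problem in $\R^3$ is one-dimensional. This was known for homogeneous solutions and $\gamma\le2/3$. In particular, minimizers in dimension $3$ have smooth free boundaries for $\gamma\le3/4$. The passage from cones to entire solutions holds in every dimension and for every $0<\gamma<1$. We also construct nonflat stable cones in $\R^3$ for exponents at which the radial cone is unstable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity theory of one-phase problems leads to two classification questions. Blow-ups at a fixed point are cones. Limits of rescalings around moving points, which govern curvature estimates, are entire solutions with no homogeneity. For the Bernoulli problem, flatness of cones is due to Caffarelli--Jerison--Kenig \cite{CJK} in dimension $3$, to Jerison--Savin \cite{JS} in dimension $4$, and to \cite{OAI} in dimensions $5$ and $6$. Entire stable solutions were classified by Chan--Fern\'andez-Real--Figalli--Serra \cite{CFFS} in dimension $3$, by Fern\'andez-Real--Serra \cite{FRS} in dimension $4$, and by Long--Zhou \cite{LZ} in dimensions $5$ and $6$.

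We study both questions for the Alt--Phillips energy \cite{Ph,AP},
\[
\mathcal E_\gamma(u,D)=\int_{D\cap\{u>0\}}\bigl(|\nabla u|^2+u^\gamma\bigr)\,dx,\qquad 0<\gamma<1 .
\]
Put $\beta=\frac2{2-\gamma}$, $\alpha=\beta\gamma\in(0,2)$ and $v=\beta u^{1/\beta}$. The Euler--Lagrange equation becomes
\begin{equation}\label{eq:main}
\Delta v=\frac\alpha2\,\frac{1-|\nabla v|^2}{v}\quad\text{in }\Om:=\{v>0\},\qquad |\nabla v|=1\quad\text{on }\partial\Om .
\end{equation}
Fern\'andez-Real \cite{FR} proved that classical stable cones in $\R^3$ are flat when $\gamma\le 2/3$, that is, $\alpha\le1$. We enlarge this range and remove the homogeneity assumption.

\begin{thm}\label{thm:main}
Let $0<\gamma\le3/4$ (see Definitions~\ref{def:classical} and \ref{def:stable} for the terminology).
\begin{enumerate}
\item[(i)] Every classical stable cone in $\R^3$ is a half-space solution, $v=(x\cdot e)_+$ with $|e|=1$.
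\item[(ii)] Every classical stable solution in $\R^3$ is one-dimensional: for some unit vector $e$ and some $-\infty\le s_-<s_+\le+\infty$,
\begin{equation}\label{eq:1D}
v(x)=(x\cdot e-s_+)_++(s_--x\cdot e)_+ .
\end{equation}
\end{enumerate}
\end{thm}

Part (i) improves the regularity of minimizers.

\begin{cor}\label{cor:min}
Let $0<\gamma\le3/4$ and let $u$ minimize $\mathcal E_\gamma(\cdot,B_1)$, $B_1\subset\R^n$. The free boundary is smooth if $n\le3$. If $n\ge4$, its singular set has Hausdorff dimension at most $n-4$.
\end{cor}

Part (ii) follows from (i) and a general principle, valid for all exponents and dimensions.

\begin{thm}\label{thm:red}
Let $n\ge2$ and $0<\gamma<1$. Assume that, for each $3\le m\le n$, all classical stable cones in $\R^m$ are half-space solutions. Then:
\begin{enumerate}
\item[(i)] every classical stable solution in $\R^n$ has the form \eqref{eq:1D};
\item[(ii)] so does every classical solution in $\R^{n+1}$ with $\partial_{n+1}v>0$ in $\Om$.
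\end{enumerate}
\end{thm}

Thus monotone solutions are one-dimensional in $\R^3$ for all $0<\gamma<1$, and in $\R^4$ for $\gamma\le3/4$.

Some restriction on $\gamma$ is necessary in Theorem~\ref{thm:main}. Savin--Yu \cite{SY} showed that the radial cone in $\R^3$ is stable exactly when $\alpha\ge 2\sqrt2-1$, that is,
\[
\gamma\ge\gamma_3:=\tfrac27\,(9-4\sqrt2)=0.9552\ldots
\]
Below $\gamma_3$ there is no stable cone of full support \cite[Proposition 3.2]{FR}. One might therefore expect flatness for all $\gamma<\gamma_3$. This is false.

\begin{thm}\label{thm:example}
There is $\gamma'<\gamma_3$ such that, for every $\gamma\in(\gamma',1)$, there is an axially symmetric classical stable cone in $\R^3$ whose zero set is a solid double cone.
\end{thm}

Hence the infimum $\gamma_*$ of the exponents admitting a nonflat classical stable cone in $\R^3$ satisfies $3/4\le\gamma_*<\gamma_3$. We have not been able to determine $\gamma_*$, and we do not expect $3/4$ to be optimal. Nor do we know whether the cones in Theorem~\ref{thm:example} are minimizers.

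\medskip

The stability inequality we use is due to Karakhanyan--Sanz-Perela \cite{KSP}; see also Carducci--Tortone \cite{CT}. Both papers rule out axially symmetric cones in certain ranges. Minimizing cones with a zero set of positive density were built in \cite{SY} for $n\ge4$ and $\gamma$ near $1$. Theorem~\ref{thm:red}(i) is the counterpart of \cite[Theorem 1.1]{LZ} for the Bernoulli problem. Our proof is different, and needs no decomposition into necks.

\subsection{Ideas of the proof}
The obstacle to Theorem~\ref{thm:red} is that a stable solution may look like $|x_n|$ at large scales, with the two sides joined by necks. We exclude this by a sheeting theorem in the spirit of Schoen--Simon \cite{SS}. We follow Bellettini \cite{Bel}, who for stable minimal hypersurfaces applied De Giorgi's iteration to the tilt of the tangent plane. (For the Allen--Cahn equation, see \cite{LLW}.) The Sternberg--Zumbrun \cite{SZ} test function $|(\partial_1v,\dots,\partial_{n-1}v)|$ is only a degenerate subsolution of the linearized equation. The new point is to correct it to a \emph{strict} subsolution which still vanishes when $\nabla v=\pm e_n$. It can then be truncated.

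For cones, \cite{FR} tests stability with the $p$-th power of the largest Hessian eigenvalue. This is a subsolution for $\frac\alpha{2+\alpha}\le p\le\frac1{2+\alpha}$, a range that is empty when $\alpha>1$. We use a power of the sum of the positive eigenvalues, which need not be a subsolution. Its defect is absorbed by the divergence of a vector field built from the negative eigenvalue. The identities and the pinching estimate of \cite{FR} are essential here.

The cones of Theorem~\ref{thm:example} are found by shooting. To prove their stability we multiply a test function by the coordinate functions, as in the inequality of Payne--P\'olya--Weinberger \cite{PPW}, and compare with the translation Jacobi fields.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:red} proves Theorem~\ref{thm:red}. Sections~\ref{sec:id} and \ref{sec:test} prove Theorem~\ref{thm:main}. Section~\ref{sec:ex} proves Theorem~\ref{thm:example}.

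\section{Preliminaries}\label{sec:prelim}

We work with $v$ throughout, and write
\[
c=\frac\alpha2\in(0,1),\qquad P=|\nabla v|^2,\qquad S=1-P,\qquad Q=\frac{cS}{v^2}=\frac{\Delta v}v .
\]

\begin{defn}\label{def:classical}
A continuous $v\ge0$ is a \emph{classical solution} in an open set if $\Om$ is the subgraph of a smooth function near each free boundary point, $v$ is smooth in $\Om$ up to the free boundary, and \eqref{eq:main} holds. A \emph{classical cone} is a nonzero $1$-homogeneous classical solution in $\R^n\setminus\{0\}$.
\end{defn}

Smoothness of $v$ up to a smooth free boundary is automatic, by Proposition~\ref{prop:reg}(c) below. It gives $Q=O(1/v)$, so $v^\alpha Q$ is locally integrable.

\begin{defn}\label{def:stable}
A classical solution is \emph{stable} if
\begin{equation}\label{eq:stab}
\int_\Om v^\alpha\bigl(|\nabla\varphi|^2-Q\varphi^2\bigr)\ge0
\end{equation}
for all Lipschitz $\varphi$ with compact support in its domain ($\R^n\setminus\{0\}$ for a cone). The function $\varphi$ need not vanish on $\partial\Om$.
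\end{defn}

Nonnegativity of second inner variations, which is the definition in \cite{FR}, implies \eqref{eq:stab} by \cite[Theorem 4.1]{KSP}.

\subsection{The linearized equation and stability}
Let $\Delta_\alpha f=v^{-\alpha}\dv(v^\alpha\nabla f)$ and $\Lin=\Delta_\alpha+Q$. Differentiating \eqref{eq:main} gives
\begin{equation}\label{eq:jacobi}
\Lin\,\partial_iv=0,\qquad \Delta_\alpha P=2|D^2v|^2+\alpha\frac{P(P-1)}{v^2}.
\end{equation}
Let $f$ be smooth up to $\partial\Om$, and $g$ Lipschitz with compact support. Since $v^\alpha$ vanishes on $\partial\Om$, integration by parts yields
\begin{equation}\label{eq:ground}
\int_\Om v^\alpha\bigl(|\nabla(fg)|^2-Qf^2g^2\bigr)=\int_\Om v^\alpha\bigl(f^2|\nabla g|^2-g^2f\Lin f\bigr).
\end{equation}
The same holds with $f$ replaced by $f_+$ and $f\Lin f$ by $f_+\Lin f$.

For a cone, write $v=|x|\psi$ and $\Om_S=\Om\cap\mathbb S^{n-1}$. Functions on $\Om_S$ are extended $0$-homogeneously, and
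\[
\QQ(\phi):=\int_{\Om_S}\psi^\alpha\bigl(|\nabla\phi|^2-Q\phi^2\bigr).
\]
Identity \eqref{eq:ground} also holds on $\Om_S$. Use polar coordinates and the sharp Hardy inequality $\int r^{2+\alpha}\eta'^2\ge\frac{(1+\alpha)^2}4\int r^\alpha\eta^2$. We find that a classical cone in $\R^3$ is stable if and only if
\begin{equation}\label{eq:hardy}
\QQ(\phi)\ge-\frac{(1+\alpha)^2}4\int_{\Om_S}\psi^\alpha\phi^2\qquad\text{for all Lipschitz }\phi .
\end{equation}

\subsection{Regularity estimates}
Parts (a) and (b) below are due to De Silva--Savin \cite{DS}. Part (a) is the rescaled form of their Lipschitz estimate if $\partial\Om\ne\varnothing$, and of their Harnack inequality otherwise. Part (c) is due to Restrepo--Ros-Oton \cite{RRO}; see also \cite{CT}.

\begin{prop}\label{prop:reg}
\begin{enumerate}
\item[(a)] A classical solution in $\R^n$ satisfies $v\le C(1+|x|)$ for some $C$.
\item[(b)] There are $\eps_0,\sigma>0$, depending only on $n$ and $\gamma$, with the following property. If a classical solution satisfies $(x_n-\eps_0)_+\le v\le(x_n+\eps_0)_+$ in $B_1$, then $\partial\Om\cap B_{1/4}$ is a graph in the direction $e_n$ with universally bounded $C^{1,\sigma}$ norm.
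\item[(c)] Suppose that $\Om$ is locally a $C^{1,\sigma}$ domain, and that $v$ is Lipschitz, comparable to the distance to $\partial\Om$, and solves the equation in $\Om$. Then $\partial\Om$ is smooth and $v$ is smooth up to $\partial\Om$. In particular $v$ is a classical solution.
\end{enumerate}
\end{prop}

The next bound is in \cite[Section 4]{FR} for cones and for solutions with nonempty free boundary. We also need it for positive solutions.

\begin{lem}\label{lem:modica}
Classical solutions in $\R^n$ and classical cones satisfy $P\le1$.
\end{lem}

\begin{proof}
For a cone, \eqref{eq:jacobi} forbids a maximum of $P$ greater than $1$. For an entire solution, suppose that $P>m>1$ somewhere. Let $\eta=1-|x|^2/R^2$ with $R$ large. The function $f=\eta^2(P-m)v^{-1/2}$ has a positive maximum in $\Om\cap B_R$. At that point $\nabla\log(P-m)=\frac12\nabla\log v-2\nabla\log\eta$ and $\Delta_\alpha\log v\le(\alpha-1)P/v^2$. So \eqref{eq:jacobi} gives
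\[
0\ge\Delta_\alpha\log f\ge\Bigl(\frac\alpha2+\frac14\Bigr)\frac P{v^2}-\frac{C\sqrt P}{vR\eta}-\frac C{R^2\eta^2}.
\]
Hence $\eta^2P\le Cv^2/R^2$ there, and $\max f\le CR^{-1/2}$ by Proposition~\ref{prop:reg}(a). This is a contradiction as $R\to\infty$.
\end{proof}

By \eqref{eq:jacobi} and the strong maximum principle, a solution with $P\le1$ is either affine or satisfies $S>0$ on each component of $\Om$. The following fact is \cite[Proposition 4.2]{FR}, whose proof is local. Here $H$ is the Laplacian of the inward distance to $\partial\Om$.

\begin{prop}\label{prop:H}
If $v$ is a classical solution near $x_0\in\partial\Om$ and $S>0$ in $\Om$ near $x_0$, then $H(x_0)>0$.
\end{prop}

\section{A reduction to cones}\label{sec:red}

In this section $n\ge2$ and $0<\gamma<1$ are arbitrary. We write $\nabla'v=(\partial_1v,\dots,\partial_{n-1}v,0)$.

\subsection{The tilt function}
Let $K=\{(s,z):s\ge0,\ |z|\le1,\ s^2+z^2\le\frac32\}$.

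\begin{lem}\label{lem:tilt}
There are $\kappa>0$ and a smooth function $\Phi\ge0$ on $K$, vanishing exactly at $(0,\pm1)$, with the following property. For every solution with $P\le1$ and every $0<\eps\le\frac12$, the function $\phi_\eps=\Phi\bigl(\sqrt{|\nabla'v|^2+\eps^2},\,\partial_nv\bigr)$ satisfies
\[
\Lin\phi_\eps\ge\kappa\bigl(|D^2v|^2+Q\bigr)\qquad\text{in }\Om .
\]
\end{lem}

\begin{proof}
\noindent{\bf Step 1: Reduction to $2\times2$ matrices.}
Put $s=\sqrt{|\nabla'v|^2+\eps^2}$, $z=\partial_nv$, $w=\nabla'v/s$ and $A=D^2v$. Then $\nabla s=Aw$ and $\nabla z=Ae_n$. By \eqref{eq:jacobi}, $\Lin\phi_\eps=\MM\Phi+\Phi_s\,\Lin s$, where
\[
\MM\Phi:=\Phi_{ss}|Aw|^2+2\Phi_{sz}\,Aw\cdot Ae_n+\Phi_{zz}|Ae_n|^2+Q\,(\Phi-s\Phi_s-z\Phi_z),
\]
and
\[
\Lin s=\frac{\NN+\eps^2Q}{s}\ge\frac\NN2,\qquad \NN:=\sum_{i<n}|Ae_i|^2-|Aw|^2\ge0 .
\]
The equation gives $(\tr A)^2=cSQ$, so
\begin{equation}\label{eq:trace}
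(\tr A)^2\le c\,(1-z^2)\,Q .
\end{equation}
Now regard $(s,z,w,A,Q)$ as independent variables. By homogeneity we may restrict them to the compact set where $(s,z)\in K$, $w\perp e_n$, $|w|\le1$, $A$ is symmetric, $Q\ge0$, \eqref{eq:trace} holds, and $|A|^2+Q=1$.

It suffices to find a smooth $\Xi\ge0$, whose only zeros on $\{s=0\}$ are $(0,\pm1)$, such that $\MM\Xi>0$ wherever $\NN=0$. Indeed, $\Phi=\Xi+Cs$ has $\MM\Phi=\MM\Xi$, and by compactness $\MM\Xi+\frac12(\Xi_s+C)\NN\ge\kappa>0$ for large $C$.

Choose coordinates with $w=|w|e_1$. Then $\NN=(1-|w|^2)|Ae_1|^2+\sum_{1<i<n}|Ae_i|^2$. So where $\NN=0$, the matrix $A$ is a $2\times2$ block on the span of $e_1,e_n$, and $Aw=Ae_1$. We assume this from now on.

\medskip
\noindent{\bf Step 2: Construction of $\Xi$.}
Let $\delta=1-c$, $r=\sqrt{1-z^2}$ and $f(z)=r-\delta/2$. For $M\ge1$ put $\sigma=\delta/(8M)$ and $\xi=(s+\sigma)/f$. Define
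\[
\Xi_1=f\,e^{-M\xi}\quad\text{where }f>0,\qquad \Xi_1=0\quad\text{elsewhere}.
\]
This function is smooth on $K$. Where $f>0$, with $\omega=e_1-\xi f'e_n$,
\[
\frac{e^{M\xi}}{1+M\xi}\,\MM\Xi_1=\frac{M^2|A\omega|^2}{f+M(s+\sigma)}+f''|Ae_n|^2+Q\Bigl(f-zf'-\frac{M\sigma}{1+M\xi}\Bigr).
\]
Here $f''=-r^{-3}$, $f-zf'=r^{-1}-\delta/2$, and $f+M(s+\sigma)\le4M$.

Since $|\omega|\ge1$, one eigenvalue of the block has modulus at most $|A\omega|$. Therefore $|Ae_n|\le|\tr A|+|A\omega|$. As $c(1+\delta/4)\le1-3\delta/4$, \eqref{eq:trace} yields
\[
|Ae_n|^2\le\Bigl(1-\frac{3\delta}4\Bigr)r^2Q+\Bigl(1+\frac4\delta\Bigr)|A\omega|^2 .
\]
Since $\delta/2<r\le1$, for $M$ large we obtain
\[
\frac{e^{M\xi}}{1+M\xi}\,\MM\Xi_1\ge|A\omega|^2+\frac\delta8\,Q .
\]
The right side is positive, because $Q=0$ and $A\omega=0$ would force $A=0$. Thus $\MM\Xi_1\ge0$ everywhere, and $\MM\Xi_1>0$ for $|z|\le\frac12$.

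Let $\Xi_2=s^2+(1-|z|)(2-|z|)$ for $|z|\ge\frac12$, extended smoothly and positively to $|z|<\frac12$. For $|z|\ge\frac12$,
\[
\MM\Xi_2=2|A|^2+(2-s^2-z^2)Q>0 .
\]
So $\Xi=\Xi_1+\tau\Xi_2$ has the required properties for small $\tau>0$.
\end{proof}

\subsection{The sheeting theorem}
Set $N=n+\alpha$.

\begin{lem}\label{lem:sobolev}
If $v$ is a classical solution with $P\le1$ and $g$ is Lipschitz with compact support, then
\[
\Bigl(\int_\Om v^\alpha|g|^{\frac N{N-1}}\Bigr)^{\frac{N-1}N}\le C(n,\alpha)\int_\Om v^\alpha|\nabla g| .
\]
\end{lem}

\begin{proof}
We have $\dv(v^\alpha\nabla v)=v^{\alpha-1}(\alpha P+cS)\ge c\,v^{\alpha-1}$. Hence
\[
c\int_\Om v^{\alpha-1}|g|\le\int_\Om v^\alpha|\nabla g| .
\]
The Euclidean Sobolev inequality, applied to $v^\alpha g$ extended by zero, then gives $\|v^\alpha g\|_{L^{n/(n-1)}}\le C\int v^\alpha|\nabla g|$. Finally,
\[
v^\alpha|g|^{\frac N{N-1}}=(v^{\alpha-1}|g|)^{\frac\alpha{N-1}}\,(v^\alpha|g|)^{\frac n{N-1}},
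\]
and H\"older's inequality concludes the proof.
\end{proof}

\begin{prop}[Sheeting]\label{prop:sheet}
For every $\theta>0$ there is $\eps=\eps(n,\gamma,\theta)>0$ with the following property. If $v$ is a classical stable solution in $B_1$ with $P\le1$, then
\[
\int_{\Om\cap B_1}v^\alpha\bigl(1-(\partial_nv)^2\bigr)\le\eps\quad\Longrightarrow\quad 1-(\partial_nv)^2\le\theta\quad\text{in }\Om\cap B_{1/2}.
\]
\end{prop}

\begin{proof}
Let $\phi=\Phi(|\nabla'v|,\partial_nv)$. It is bounded, satisfies $|\nabla\phi|\le C|D^2v|$, and is small exactly when $1-(\partial_nv)^2$ is small. For $0<k\le\kappa$, Lemma~\ref{lem:tilt} gives $\Lin(\phi_{\eps'}-k)\ge\kappa|D^2v|^2$. Test \eqref{eq:stab} with $(\phi_{\eps'}-k)_+\eta$, use \eqref{eq:ground}, and let $\eps'\to0$:
\begin{equation}\label{eq:cacc}
\kappa\int v^\alpha(\phi-k)_+|D^2v|^2\eta^2\le\int v^\alpha(\phi-k)_+^2|\nabla\eta|^2 .
\end{equation}

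Fix $k\le\kappa/2$ such that $\phi\le2k$ implies $1-(\partial_nv)^2\le\theta$. For $j\ge0$ put
\[
r_j=\tfrac12+2^{-j-1},\quad k_j=(2-2^{-j})k,\quad \ell_j=\tfrac12(k_j+k_{j+1}),\quad m_j=\int_{\Om\cap B_{r_j}\cap\{\phi>k_j\}}v^\alpha .
\]
Take a cutoff $\eta$ supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\eta|\le C2^j$. By \eqref{eq:cacc} at the level $k_j$,
\[
\int_{\{\phi>\ell_j\}}v^\alpha|D^2v|^2\eta^2\le C_k\,8^jm_j .
\]
Let $g=\eta\min\{(\phi-\ell_j)_+,\,k_{j+1}-\ell_j\}$. By Cauchy--Schwarz, $\int v^\alpha|\nabla g|\le C_k3^jm_j$. Lemma~\ref{lem:sobolev} therefore gives
\[
m_{j+1}^{1-1/N}\le C_k\,6^j\,m_j .
\]
Hence $m_j\to0$ if $m_0$ is small, and $m_0\le C_k\eps$ by Chebyshev's inequality. So $\phi\le2k$ in $\Om\cap B_{1/2}$.
\end{proof}

\subsection{Blow-downs}
Let $\Sbar$ be the set of locally uniform limits of classical stable solutions in $\R^n$. It is closed, and invariant under rigid motions and under $w\mapsto w(rx)/r$. By Lemma~\ref{lem:modica} its elements are $1$-Lipschitz.

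If $w_j\to w$ in $\Sbar$, the convergence is smooth in $\{w>0\}$. So $w_j^\alpha F(\nabla w_j)\to w^\alpha F(\nabla w)$ in $L^1_{\rm loc}$ for every continuous $F$. Consequently each $w\in\Sbar$ has the following properties.
\begin{itemize}
\item It solves the equation in $\{w>0\}$. It satisfies \eqref{eq:stab}, by Fatou's lemma. If it depends on only $m$ variables, wide cutoffs in the others give \eqref{eq:stab} in $\R^m$.
\item Since $\Delta w^2\ge\alpha$ in $\{w>0\}$, we have $\sup_{B_r(x)}w^2\ge\frac\alpha{2n}r^2$ for $x\in\overline{\{w>0\}}$.
\item Weiss's monotonicity formula \cite{We} holds: the function
\[
r^{-N}\int_{B_r}w^\alpha(|\nabla w|^2+1)-\beta^{-1}r^{-N-1}\int_{\partial B_r}w^{\alpha+2}
\]
has derivative $2r^{-N-2}\int_{\partial B_r}w^\alpha(x\cdot\nabla w-w)^2$.
\end{itemize}
Thus blow-ups at free boundary points, and blow-downs of nonzero elements, are nonzero $1$-homogeneous elements of $\Sbar$. We call $(x\cdot e)_+$ and $|x\cdot e|$, with $|e|=1$, the \emph{flat profiles}.

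\begin{lem}\label{lem:flatpoint}
Let $w\in\Sbar$, and suppose that some blow-up at $x_0\in\partial\{w>0\}$ is a flat profile. Then either $w$ is a classical solution near $x_0$, or $w=|(x-x_0)\cdot e|$ in $\R^n$ for some unit vector $e$.
\end{lem}

\begin{proof}
Let $\eps>0$ be small. After a rigid motion and a dilation, $x_0=0$ and there are classical stable solutions $v_j\to w$ which are $\eps$-close to $(x_n)_+$ or to $|x_n|$ in $B_4$. By Proposition~\ref{prop:sheet} we may also assume $|\partial_nv_j|\ge\frac12$ in $\{v_j>0\}\cap B_2$.

Let $v_j^\pm$ equal $v_j$ where $\pm\partial_nv_j>0$, and zero elsewhere. Both are classical solutions in $B_2$. From any point where $v_j^\pm$ is positive, it grows at rate at least $\frac12$ in the direction $\pm e_n$. It follows that
\[
(x_n-\eps)_+\le v_j^+\le(x_n+3\eps)_+\quad\text{in }B_1 .
\]
For the profile $|x_n|$ the reflected bounds hold for $v_j^-$. For the profile $(x_n)_+$ we get $v_j^-=0$ in $B_1$.

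By Proposition~\ref{prop:reg}(b), the free boundaries of $v_j^\pm$ subconverge to $C^{1,\sigma}$ graphs. The limits $w^\pm$ are comparable to the distance to these graphs on one side, and vanish on the other. By Proposition~\ref{prop:reg}(c), near $0$ we have $w=w^++w^-$, where $w^\pm$ are classical solutions with disjoint positivity sets.

If only one of the two free boundaries passes through $0$, we are done. Otherwise they touch there, so their mean curvatures satisfy $H^+(0)+H^-(0)\le0$. By Proposition~\ref{prop:H}, $H^\pm(0)>0$ unless $w^\pm$ is affine where positive, in which case $H^\pm(0)=0$. So both are affine, and $w=|x\cdot e|$ near $0$. By the strong maximum principle for $S$, $w$ is affine on the two adjacent components of $\{w>0\}$. These components are then the two half-spaces.
\end{proof}

\begin{prop}\label{prop:dimred}
Let $2\le m\le n$, and assume that classical stable cones are half-space solutions in dimensions $3,\dots,m-1$. Let $w\in\Sbar$ be nonzero, $1$-homogeneous, and a function of $x_1,\dots,x_m$ only. Then either $w$ is a flat profile, or $m\ge3$ and $w$ is a classical stable cone in $\R^m$.
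\end{prop}

\begin{proof}
Let $m=2$, and write $w=r\psi(\theta)$. The equation gives $(\psi^\alpha S)'=0$ where $\psi>0$. If $\psi$ has a zero, then $S=0$ on every component, and $w$ is a flat profile. Suppose instead that $\psi>0$. A computation gives $\Lin w^{-c}=c(1-c)w^{-c-2}$. Then \eqref{eq:stab} and \eqref{eq:ground} yield
\[
\int_{\R^2}|\nabla\eta|^2\ge c(1-c)\int_{\R^2}\frac{\eta^2}{|x|^2}\qquad\text{for all }\eta\in C_c^\infty(\R^2\setminus\{0\}),
\]
which is false.

For $m\ge3$ we use induction. A blow-up at a free boundary point $x_0\in\R^m\setminus\{0\}$ is invariant in the direction $x_0$. It depends on $m-1$ variables, so it is a flat profile. Lemma~\ref{lem:flatpoint} now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
(i) Let $v\not\equiv0$ be stable in $\R^n$. By Proposition~\ref{prop:dimred}, some sequence $v(R_jx)/R_j$ with $R_j\to\infty$ converges to a flat profile, say with $e=e_n$. By Proposition~\ref{prop:sheet},
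\[
\sup_{\Om\cap B_{R_j/2}}\bigl(1-(\partial_nv)^2\bigr)\to0 .
\]
So $\nabla v=\pm e_n$ on each component of $\Om$, which gives \eqref{eq:1D}.

(ii) Let $f=\partial_{n+1}v>0$. Then $\Lin(f+\eps)=\eps Q$. Apply \eqref{eq:ground} to $f+\eps$ and $g=\varphi/(f+\eps)$, and let $\eps\to0$. This shows that $v$ is stable. By the argument in (i), it suffices to show that a blow-down $w$ is a flat profile. By Proposition~\ref{prop:dimred} in $\R^{n+1}$, we may assume that $w$ is a classical cone.

On a component $\mathcal V$ of $\{w>0\}$, the function $f=\partial_{n+1}w\ge0$ is either zero or positive. If it is zero, $w\mathbf 1_{\mathcal V}$ is invariant in the direction $e_{n+1}$. It then equals its blow-up at the smooth point $e_{n+1}$, so it is linear in $\mathcal V$.

If $f>0$, apply \eqref{eq:ground} on $\mathcal V\cap\mathbb S^n$ to $f+\eps$ and $g=\partial_iw/(f+\eps)$. The left side vanishes, because $\Lin\partial_iw=0$. Letting $\eps\to0$ shows that $\partial_iw/f$ is constant for each $i$. So $\nabla w$ has constant direction, and by homogeneity $w$ is again linear in $\mathcal V$. Hence $w$ is a flat profile.
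\end{proof}

\section{Identities for classical cones}\label{sec:id}

Let $v=|x|\psi$ be a classical cone in $\R^3$ with $\partial\Om_S\ne\varnothing$. Let $\Sigma$ be a component of $\Om_S$ over which $v$ is not linear. We denote by $a\ge b$ the eigenvalues of $\nabla^2\psi+\psi\,g_{\mathbb S^2}$, and put $T=a+b=\psi Q$. Subscripts $1,2$ denote derivatives along orthonormal eigenvectors for $a$ and $b$ respectively. Note that $P=\psi^2+\psi_1^2+\psi_2^2$.

The next statement collects Lemmas 5.1, 5.2, 5.4 and Proposition 5.5 of \cite{FR}. They are proved there for all $0<\gamma<1$, with $a=\lambda_M$ and $b=\lambda_m$.

\begin{prop}\label{prop:FR}
We have $T>0$ and $T+\alpha b\ge0$ on $\overline\Sigma$, with $T+\alpha b=0$ on $\partial\Sigma$. In $\Sigma$,
\begin{gather*}
\psi T_1=-(T+\alpha a)\psi_1,\qquad \psi T_2=-(T+\alpha b)\psi_2,\\
\Lin T=(2+\alpha)T-\frac\alpha\psi(a^2+b^2)+\frac2{\psi^2}\bigl((T+\alpha a)\psi_1^2+(T+\alpha b)\psi_2^2\bigr),
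\end{gather*}
and, where $a>b$,
\[
\Lin a=(2+\alpha)a-\frac\alpha\psi a^2+\frac{2(T+\alpha a)}{\psi^2}\psi_1^2+\frac{2(a_2^2+b_1^2)}{a-b}.
\]
\end{prop}

On $\{b<0\}$ it is convenient to use the variables
\[
t=\psi T=c(1-P),\qquad X=\psi a,\qquad Y=-\psi b,\qquad D=X+Y,
\]
so that $X=t+Y$. The two free third derivatives are encoded by $\nu=(\nu_1,\nu_2)$, where
\[
\psi^2b_1=D\psi_1+X\nu_1,\qquad \psi^2a_2=X\nu_2 .
\]

\begin{lem}\label{lem:id}
On $\{b<0\}$,
\begin{align*}
\psi\nabla\log a&=\bigl(-(2+\alpha)\psi_1-\nu_1,\ \nu_2\bigr),\\
\psi\nabla Y&=\bigl(-X(\psi_1+\nu_1),\ (X-\alpha Y)\psi_2+X\nu_2\bigr),\\
\psi^2\Delta_\alpha\log a&=(2+\alpha)\psi^2-t-\alpha X-\alpha(2+\alpha)\psi_1^2-2\alpha\psi_1\nu_1+\frac tD|\nu|^2,\\
\psi^2\Delta_\alpha Y&=\alpha Y(P+Y)+2X\,\nu\cdot\nabla\psi+\frac{2X^2}D|\nu|^2,\\
\psi^2\Delta_\alpha\log\psi&=t-2\psi^2+(\alpha-1)|\nabla\psi|^2 .
\end{align*}
\end{lem}

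\begin{proof}
The last identity follows from $\Delta\psi=T-2\psi$ on the sphere. The first two follow from the formula for $\nabla T$, since $a_1=T_1-b_1$, $b_2=T_2-a_2$ and $t+D=2X$. Put
\[
R=\frac2D\bigl(X^2\nu_2^2+(D\psi_1+X\nu_1)^2\bigr).
\]
Proposition~\ref{prop:FR}, together with $\Lin b=\Lin T-\Lin a$, gives
\begin{align*}
\psi^3\Delta_\alpha a&=(2+\alpha)\psi^2X-(t+\alpha X)X+2(t+\alpha X)\psi_1^2+R,\\
\psi^3\Delta_\alpha b&=-(2+\alpha)\psi^2Y+(t-\alpha Y)Y+2(t-\alpha Y)\psi_2^2-R .
\end{align*}
Substitute these in $\Delta_\alpha\log a=a^{-1}\Delta_\alpha a-|\nabla\log a|^2$ and in
\[
\Delta_\alpha Y=-\psi\Delta_\alpha b-b\,\Delta_\alpha\psi-2\nabla b\cdot\nabla\psi ,
\]
where $\psi\Delta_\alpha\psi=t-2\psi^2+\alpha|\nabla\psi|^2$. This gives the two remaining identities.
\end{proof}

\section{Properties of the test function}\label{sec:test}

We keep the setting of Section~\ref{sec:id}, and assume $1\le\alpha\le\frac65$, that is, $\frac23\le\gamma\le\frac34$. Fix
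\[
p=0.38,\qquad \mu=p(2+\alpha)\in[1.14,\,1.216],\qquad \varkappa=\frac1p-1-\alpha\ge1.63-\alpha .
\]
All decimals are exact. Our test function is $G=\max\{a,T\}^p$. It equals $G_+=T^p$ on $\{b\ge0\}$ and $G_-=a^p$ on $\{b<0\}$. We pair these with the vector fields
\[
V_+=p\,\psi^\alpha G_+^2\,\nabla\log T,\qquad
V_-=p\,\psi^\alpha G_-^2\bigl(\nabla\log a+2\nabla Y+0.8\,Y\nabla\log\psi\bigr),
\]
and set
\[
E_\pm=\frac{\psi^2}{p\,G_\pm^2}\Bigl(\psi^{-\alpha}\dv V_\pm+QG_\pm^2-|\nabla G_\pm|^2-\mu G_\pm^2\Bigr).
\]

\begin{lem}\label{lem:plus}
$E_+\ge0$ on $\{b\ge0\}$.
\end{lem}

\begin{proof}
Let $\tau_1=1+\alpha a/T$ and $\tau_2=1+\alpha b/T$. Both lie in $[1,1+\alpha]$. By Proposition~\ref{prop:FR},
\[
E_+=\Bigl(\frac1p-1-\alpha\frac{a^2+b^2}{T^2}\Bigr)t+\sum_{i=1,2}\tau_i\bigl(2-(1-p)\tau_i\bigr)\psi_i^2 .
\]
The first coefficient is at least $\varkappa>0$, and $(1-p)(1+\alpha)<2$.
\end{proof}

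\begin{lem}\label{lem:minus}
$E_-\ge0$ on $\{b<0\}$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1: The expression for $E_-$.}
By definition,
\begin{multline*}
\frac{E_-}{\psi^2}=\frac Qp-(2+\alpha)+\Delta_\alpha\log a+p|\nabla\log a|^2+2\Delta_\alpha Y+4p\,\nabla\log a\cdot\nabla Y\\
+0.8\bigl(\nabla Y\cdot\nabla\log\psi+Y\Delta_\alpha\log\psi+2pY\,\nabla\log a\cdot\nabla\log\psi\bigr).
\end{multline*}
Let $\zeta=Y/t$. The pinching inequality $T+\alpha b\ge0$ gives $0<\zeta\le1/\alpha\le1$. Inserting Lemma~\ref{lem:id} we obtain
\begin{equation}\label{eq:E}
E_-=E_0-1.6\,Y\psi^2+F_1+F_2,
\end{equation}
where
\begin{align*}
E_0&=\varkappa t-\alpha Y+2\alpha Y(P+Y)+0.8\,tY,\\
F_1&=A\nu_1^2+tB_1\nu_1\psi_1+tC_1\psi_1^2+(\mu-\alpha)\bigl(2\nu_1\psi_1+(2+\alpha)\psi_1^2\bigr),\\
F_2&=A\nu_2^2+tB_2\nu_2\psi_2+tC_2\psi_2^2,
\end{align*}
with $A=p+\frac tD+4X\bigl(p+\frac XD\bigr)$ and
\begin{align*}
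B_1&=4.72+4\mu+(4.112+4\mu)\zeta, & C_1&=4\mu-0.8+(2.4\mu+0.8\alpha-1.6)\zeta,\\
B_2&=6.32+(6.928-1.52\alpha)\zeta, & C_2&=0.8 .
\end{align*}
In our range,
\begin{equation}\label{eq:BC}
0<B_1\le9.584+8.976\zeta,\qquad 0<B_2\le6.32+5.408\zeta,\qquad C_1\ge3.76+1.93\zeta .
\end{equation}

\medskip
\noindent{\bf Step 2: Lower bounds for $E_0$ and $A$.}
Using $1=P+2t/\alpha$,
\[
\frac{E_0}t=P(\varkappa+\alpha\zeta)+t\Bigl(\frac{2\varkappa}\alpha-1.2\zeta+2\alpha\zeta^2\Bigr).
\]
Here $\varkappa+\alpha\zeta\ge0.43+1.2\zeta$. The last bracket is at least $3.26/\alpha-2-1.2\zeta+2\alpha\zeta^2$, which decreases in $\alpha\in[1,1.2]$. It is therefore at least $0.716-1.2\zeta+2.4\zeta^2$. This exceeds $(0.3+\zeta)^2$, since $1.8^2<4\cdot0.626\cdot1.4$. Thus
\begin{equation}\label{eq:E0}
E_0\ge t\bigl(P(0.43+1.2\zeta)+t(0.3+\zeta)^2\bigr).
\end{equation}
Next, $A=A_0+tA_1$ with
\[
A_0=0.38+\frac1{1+2\zeta},\qquad A_1=4.52+3.52\zeta+\frac1{1+2\zeta}.
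\]
Use $\frac1{1+2\zeta}\ge0.64-0.32\zeta$, which is the tangent line at $\zeta=\frac34$, and $1\ge P+\frac53t$. We get
\begin{equation}\label{eq:A}
A\ge P(1.02-0.32\zeta)+t(6.86+2.66\zeta).
\end{equation}

\medskip
\noindent{\bf Step 3: Conclusion.}
We minimize $F_i$ over $\nu_i$. Note that $0<\mu-\alpha\le0.14$, so $2(\mu-\alpha)\le3A_0$. Also $B_1\le3A_1$. Hence, when $\psi_1\ne0$, the minimum of $F_1$ occurs at some $\nu_1/\psi_1\ge-\frac32$, where the last term of $F_1$ is nonnegative. For $i=1,2$ it follows that
\[
F_i\ge\Bigl(tC_i-\frac{t^2B_i^2}{4A}\Bigr)\psi_i^2 .
\]
Since $\psi^2+\psi_1^2+\psi_2^2=P$, by \eqref{eq:E} it suffices to prove
\[
E_0\ge1.6\,YP\qquad\text{and}\qquad A\Bigl(\frac{E_0}t+PC_i\Bigr)\ge Pt\,\frac{B_i^2}4\quad(i=1,2).
\]
The first inequality follows from \eqref{eq:E0}, as $0.43+1.2\zeta\ge1.6\zeta$.

For the others, let $\ell_1=4.19+3.13\zeta$ and $\ell_2=1.23+1.2\zeta$. By \eqref{eq:BC}, \eqref{eq:E0}, \eqref{eq:A} and Cauchy--Schwarz, the left side is at least $Pt\,\Gamma_i^2$, where
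\[
\Gamma_i(\zeta)=\sqrt{\ell_i\,(6.86+2.66\zeta)}+(0.3+\zeta)\sqrt{1.02-0.32\zeta}.
\]
Both summands are concave on $[0,1]$, and the bounds for $B_i$ in \eqref{eq:BC} are affine. So $\Gamma_i\ge B_i/2$ needs to be checked only at the endpoints:
\begin{align*}
\Gamma_1(0)&>5.66>4.792, & \Gamma_1(1)&>9.43>9.28,\\
\Gamma_2(0)&>3.20>3.16, & \Gamma_2(1)&>5.89>5.864.\qedhere
\end{align*}
\end{proof}

It remains to join the two regions.

\begin{prop}\label{prop:unstable}
$\displaystyle\int_\Sigma\psi^\alpha\bigl(QG^2-|\nabla G|^2\bigr)\ge\mu\int_\Sigma\psi^\alpha G^2$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:FR}, $G$ is positive and Lipschitz on $\overline\Sigma$, and $b<0$ on $\partial\Sigma$. So $\{b=0\}$ is a compact subset of $\Sigma$. Near it the eigenvalues are simple, both fields $V_\pm$ are smooth, and
\[
V_--V_+=-p\,\psi^\alpha T^{2p}\Bigl(\frac1T+2\psi\Bigr)\nabla b+O(|b|).
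\]
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_\eps=\chi(-b/\eps)$ and $V_\eps=(1-\chi_\eps)V_++\chi_\eps V_-$. The term in $\nabla b$ above has the favorable sign, so
\[
\dv V_\eps\ge(1-\chi_\eps)\dv V_++\chi_\eps\dv V_--C\,\mathbf 1_{\{-\eps<b<0\}} .
\]
Near $\partial\Sigma$ the functions $a$ and $b$ are smooth up to the boundary and $Y/\psi=-b$. Thus $V_\eps=O(\psi^\alpha)$ there, and $\int_\Sigma\dv V_\eps=0$. Letting $\eps\to0$,
\[
\int_{\{b\ge0\}}\dv V_++\int_{\{b<0\}}\dv V_-\le0 .
\]
Since $\nabla G=\nabla G_+$ almost everywhere on $\{b\ge0\}$, the claim follows from Lemmas~\ref{lem:plus} and \ref{lem:minus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\gamma\le2/3$, part (i) is \cite[Theorem 1.1]{FR}, whose proof uses stability only through \eqref{eq:stab}. Let $1\le\alpha\le\frac65$. Stable cones of full support are excluded by \cite[Proposition 3.2]{FR}, since $\gamma<\gamma_3$.

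Suppose that $v$ is not linear over some component $\Sigma$. Then Proposition~\ref{prop:unstable} and \eqref{eq:hardy} give
\[
0.38\,(2+\alpha)\le\frac{(1+\alpha)^2}4 .
\]
This fails at $\alpha=1$ (as $1.14>1$) and at $\alpha=\frac65$ (as $1.216>1.21$), hence in between by convexity. So $v$ is linear on each component of $\Om$. As $|x\cdot e|$ is not classical, $v$ is a half-space solution.

Part (ii) follows from (i) and Theorem~\ref{thm:red}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
This follows from Theorem~\ref{thm:main}(i) by the standard dimension reduction for minimizers and the regularity of flat free boundaries, exactly as in \cite[Corollary 1.2]{FR}; see \cite{AP,DS,RRO} and \cite[Appendix A]{FY}.
\end{proof}

\section{A stable double cone}\label{sec:ex}

Let $0<\alpha<2$, and let $\theta$ be the angle from $e_3$. We look for $v=|x|\psi(\theta)$, with $\psi$ even about $\pi/2$. In this section
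\[
a=\psi+\psi'\cot\theta,\qquad b=\psi+\psi'',\qquad h=\psi\cos\theta-\psi'\sin\theta .
\]
On the sphere, $\nabla v=(x_1a,\,x_2a,\,h)$. The equation reads $\psi(a+b)=cS$. Direct differentiation gives
\begin{equation}\label{eq:ode}
\begin{gathered}
h'=-b\sin\theta,\qquad a'=(b-a)\cot\theta,\qquad P'=2\psi'b,\\
(\psi^\alpha S)'=2\psi^\alpha\psi'a,\qquad (\psi^{\alpha+1}b\sin\theta)'=\psi^\alpha ah .
\end{gathered}
\end{equation}
The function $m_0\sin\theta$, with $m_0^2=c/(1+c)$, is a solution with $P=m_0^2<1$.

\begin{prop}\label{prop:exist}
There is a classical cone with $\Om_S=\{\theta_*<\theta<\pi-\theta_*\}$ and $m=\psi(\pi/2)\in(m_0,1]$ such that, on $[\theta_*,\pi/2)$,
\[
h<0,\qquad \psi'>0,\qquad m\le a\le\cot\theta_* .
\]
Moreover $\theta_*\ge\bar\theta$, where $\bar\theta>0$ depends continuously on $\alpha$.
\end{prop}

\begin{proof}
For $m\in(m_0,2]$, solve the equation with $\psi(\pi/2)=m$ and $\psi'(\pi/2)=0$. Then $b(\pi/2)<0$, so $h<0$ just below $\pi/2$. Let $(\theta_m,\pi/2)$ be the maximal interval in $(0,\pi/2)$ on which $\psi>0$ and $h<0$. There $\psi'>0$ and $(\psi/\sin\theta)'=-h/\sin^2\theta>0$, so $\psi\le2\sin\theta$.

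Since $\Lin\partial_3v=0$, the function $g=\psi^ch$ satisfies, in the variable $y=\log\tan(\theta/2)$,
\[
g_{yy}+\sin^2\theta\,\Bigl(\frac{c(1-c)}{\psi^2}+c(1+c)\Bigr)g=0 .
\]
The coefficient is at least $c(1-c)/4$. Sturm's comparison theorem bounds the length of our interval in the variable $y$. Hence $\theta_m\ge\bar\theta>0$.

Let $U$ be the set of $m$ for which $P>1$ somewhere on $(\theta_m,\pi/2]$. It is open and contains $(1,2]$. Let $O$ be the set of $m\notin U$ with $\psi(\theta_m)>0$. It contains all $m$ near $m_0$, by continuous dependence on $[\bar\theta/2,\pi/2]$.

The set $O$ is also open. Indeed, let $m\in O$. The strong maximum principle gives $P<1$ on $(\theta_m,\pi/2]$. At $\theta_m$ the function $h$ has a simple zero, so $b>0$ and $\psi'>0$ there. Then $P'(\theta_m)>0$, whence $P(\theta_m)<1$. The sign change of $h$ and these strict inequalities persist for nearby $m$.

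By connectedness, some $m\in(m_0,1]$ lies in neither set. For this $m$, put $\theta_*=\theta_m$. Then $\psi(\theta_*)=0$ and $P\le1$. By \eqref{eq:ode}, $S=O(\psi)$, so $\psi'(\theta_*)=1$ and $b$ is bounded. Extend $\psi$ evenly, and then by zero. By Proposition~\ref{prop:reg}(c) this gives a classical cone.

Finally, $a>0$, and the last identity in \eqref{eq:ode} gives $b<0$. So $a$ decreases from $\cot\theta_*$ to $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Take a cone from Proposition~\ref{prop:exist}, and put $\tilde a=h/\cos\theta$. This function is smooth and negative on $\overline{\Om_S}$. For Lipschitz $\phi$ we have $\sum_i|\nabla(x_i\phi)|^2=|\nabla\phi|^2+2\phi^2$ on the sphere. Moreover $x_i\phi=(\phi/a)\,\partial_iv$ for $i=1,2$, and $x_3\phi=(\phi/\tilde a)\,\partial_3v$. By \eqref{eq:jacobi} and \eqref{eq:ground},
\begin{equation}\label{eq:ppw}
\QQ(\phi)+2\int\psi^\alpha\phi^2=\sum_i\QQ(x_i\phi)=\int\psi^\alpha\Bigl(a^2\sin^2\theta\,\Bigl|\nabla\frac\phi a\Bigr|^2+h^2\Bigl|\nabla\frac\phi{\tilde a}\Bigr|^2\Bigr).
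\end{equation}
By \eqref{eq:hardy}, the cone is therefore stable whenever $(1+\alpha)^2\ge8$, that is, $\gamma\ge\gamma_3$.

To go below $\gamma_3$, it suffices to show that the right side of \eqref{eq:ppw} is at least $\eps\int\psi^\alpha\phi^2$, with $\eps>0$ uniform for $\alpha$ near $2\sqrt2-1$. Suppose not. Then there are $\alpha_j\to2\sqrt2-1$, cones $\psi_j$, and functions $g_j=\phi_j/a_j$, such that $\int\psi_j^{\alpha_j}g_j^2=1$ and the right side of \eqref{eq:ppw} tends to zero. Here we used the uniform bounds on $a_j$.

Along a subsequence, $\psi_j(\pi/2)\to m$. We have $m>m_0$, since otherwise $\theta_*\to0$ by continuous dependence. On a fixed band around the equator, $\psi_j$ converges smoothly to a solution $\psi$. On that band, $g_j$ subconverges in $H^1$ to a constant $\bar g$. The weights $\psi_j^{\alpha_j}$ increase towards the equator and $\sin\theta$ is bounded below. So integration along meridians gives $\int\psi_j^{\alpha_j}(g_j-\bar g)^2\to0$ on the whole of $\Om_S$. Hence $\bar g\ne0$.

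The last term in \eqref{eq:ppw} now forces $a/\tilde a$ to be constant on the band. Thus $\nabla v$ is parallel to $(x_1,x_2,-\lambda x_3)$ for some constant $\lambda$, and by homogeneity $v^2$ is a quadratic polynomial there. Since $\Delta v^2=\alpha+(2-\alpha)P$, it follows that $P$ is constant. But $m>m_0$ gives $b(\pi/2)<0$ and $\psi''(\pi/2)<0$. So $P'=2\psi'b\ne0$ just off the equator, a contradiction.
\end{proof}

\end{document}
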